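\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\p}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\bK}{\mathbf K}
\newcommand{\bk}{\mathbf k}
\newcommand{\sK}{{}^*\!K}
\newcommand{\sC}{{}^*\C}
\newcommand{\hh}{\widehat h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
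\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ddb}{\mathrm i\partial\bar\partial}

\title{The uniform geometric dynamical Northcott property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gauthier and Vigny showed that, for a polarized endomorphism over a function field of characteristic zero, the rational points of canonical height zero are eventually mapped into finitely many periodic isotrivial subvarieties. We prove that this holds uniformly and with a height gap. Over a curve, all the constants depend only on the numerical type of the endomorphism and on the gonality. For a non-isotrivial endomorphism, the rational points of height below a uniform multiple of the moduli height lie in a proper subvariety of uniformly bounded degree.

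This gives, in every dimension, the function field versions of the uniform boundedness conjecture of Morton and Silverman and of the dynamical Lang conjecture. The proof differentiates small points with respect to the parameter and studies the invariant foliation to which they are tangent.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Polarized endomorphisms over function fields}

Let $\bk$ be an algebraically closed field of characteristic zero, and let $\bK=\bk(B)$ be the function field of a smooth projective curve. The \emph{gonality} $\gon(\bK)$ is the least degree of a non-constant map $B\to\p^1$. We normalize the Weil height $h$ on $\p^r(\bar\bK)$ so that the height of a $\bK$-point is the degree of the corresponding map $B\to\p^r$.

\begin{definition}
A \emph{polarized endomorphism of type $(r,\delta,d)$} over $\bK$ is a triple $(X,f,L)$ in which $X\subset\p^r_\bK$ is geometrically integral of degree at most $\delta$, $L=\cO(1)|_X$, and $f:X\to X$ is a morphism with $f^*L\simeq L^{\otimes d}$, where $d\geq2$. It is \emph{isotrivial} if the triple induced on the normalization of $X_{\bar\bK}$ is isomorphic to a triple defined over $\bk$.
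\end{definition}

Any polarized endomorphism takes this form once $L$ is replaced by a power. Isotriviality is unchanged when $f$ is replaced by an iterate \cite[Lemma~3.2]{GV}, or $L$ by a power. We can therefore speak of isotrivial periodic subvarieties of $X_{\bar\bK}$. Periodic points are the simplest examples.

The \emph{canonical height} is $\hh_f=\lim_n d^{-n}h\circ f^n$. When $X$ is normal, each basis of $H^0(X_{\bar\bK},L)$ embeds the graph of $f$ in a product of two projective spaces. We define the \emph{moduli height} $h(f)$ as the infimum, over all such bases, of the height of the Chow point of this graph. For $X=\p^r$, any Weil height of the class of $f$ in the moduli space is at most a constant times $\max(1,h(f))$.

\subsection{The Northcott property and uniform boundedness}

Benedetto \cite{Ben}, for polynomials, and Baker \cite{Ba} proved that a non-isotrivial rational map of $\p^1_\bK$ has finitely many $\bK$-points of sufficiently small height. Chatzidakis and Hrushovski \cite{CH} treated points of height zero in higher dimension under a primitivity assumption. The general statement is the following.

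\begin{theorem}[Gauthier--Vigny {\cite[Theorem~1, Corollary~1.5]{GV}}]\label{tm:GV}
Let $(X,f,L)$ be a non-isotrivial polarized endomorphism, with $X$ normal, over the function field $\bK$ of a normal projective $\bk$-variety. There are a closed set $Y\subsetneq X$ with $f(Y)=Y$, whose components are periodic and isotrivial, and an integer $n_0$, such that $f^{n_0}(x)\in Y$ for all $x\in X(\bK)$ with $\hh_f(x)=0$. In particular, these points are not Zariski dense.
\end{theorem}

Y.~Zhang \cite{YZ} later showed that the canonical height of an endomorphism of $\p^r$ over a complex function field has a gap above zero. In all these results the constants depend on $f$.

Two conjectures predict that they should not. The first is the function field version of the uniform boundedness conjecture of Morton and Silverman \cite{MS}; see \cite{JX} for its formulation in terms of gonality. The second is Silverman's dynamical version of Lang's conjecture \cite{Sil}, a lower bound for $\hh_f$ proportional to the height of $f$. The following cases are known.
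\begin{itemize}
\item Uniform boundedness holds for flexible Latt\`es maps \cite{NS} and for the family $z^d+c$ \cite{DP}.
\item Looper \cite{Lo} proved both conjectures for polynomials, assuming the $abcd$ conjecture.
\item Ji and Xie \cite{JX} proved uniform boundedness along a fixed curve in the moduli space, with a bound depending on that curve. In dimension at least two they assume that the family bifurcates.
\item Looper and Yap \cite{LY} proved both statements for abelian varieties, and Gao and Gu \cite{GG} gave another proof. The height bound for elliptic curves, in terms of the genus, is due to Hindry and Silverman \cite{HS}.
\end{itemize}
To our knowledge, both conjectures were open for rational maps of $\p^1$.

\subsection{The uniform Northcott property}

The \emph{degree} of a closed subset of $\p^r$ is the sum of the degrees of its geometric irreducible components.

\begin{Theorem}\label{tm:A}
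Given $r,\delta,d,\gamma$, there exist $c>0$ and $D\geq1$ with the following property. Assume $\gon(\bK)\leq\gamma$, and let $(X,f,L)$ be a non-isotrivial polarized endomorphism of type $(r,\delta,d)$ over $\bK$, with $X$ normal. Then there is a closed set $Z\subsetneq X$ of degree at most $D$, with $f(Z)\subset Z$, which contains
\[\{x\in X(\bK)\,:\ \hh_f(x)\leq c\cdot\max(1,h(f))\}.\]
\end{Theorem}

The second result is the uniform version of Theorem~\ref{tm:GV}. It treats all points of bounded gonality at once.

\begin{Theorem}\label{tm:B}
Given $r,\delta,d,\gamma$, there exist $\varepsilon>0$ and $n_0,D\geq1$ with the following property. For every polarized endomorphism $(X,f,L)$ of type $(r,\delta,d)$ over any field $\bK$ as above, there is a closed set $Y\subset X$ of degree at most $D$ such that
\begin{enumerate}
\item $f(Y)=Y$, and the geometric components of $Y$ are periodic and isotrivial;
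\item if $x\in X(\bar\bK)$ satisfies $\gon(\bK(x))\leq\gamma$ and $[\bK(x):\bK]\,\hh_f(x)\leq\varepsilon$, then $\hh_f(x)=0$ and $f^{n_0}(x)\in Y$.
\end{enumerate}
\end{Theorem}

The two conjectures follow.

\begin{corollary}[Uniform boundedness]\label{cor:UB}
There is $C=C(r,d,\gamma)$ such that, for every non-isotrivial endomorphism $f$ of $\p^r_\bK$ of degree $d$, the preperiodic points $x\in\p^r(\bar\bK)$ with $\gon(\bK(x))\leq\gamma$ lie in a proper closed set of degree at most $C$. If $f$ has no periodic isotrivial subvariety of positive dimension, in particular if $r=1$, there are at most $C$ such points.
\end{corollary}

\begin{corollary}[Dynamical Lang conjecture]\label{cor:Lang}
In the setting of Theorem~\ref{tm:A}, every $x\in X(\bK)$ with Zariski dense orbit satisfies $\hh_f(x)>c\cdot\max(1,h(f))$. When $X=\p^1$, this applies to every non-preperiodic point.
\end{corollary}

\begin{remark}
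\begin{enumerate}
\item The order of magnitude in $h(f)$ is optimal: for $f(z)=z^2+a$, one has $\hh_f(0)=h(a)/2$. The dependence on $\gamma$ is necessary, since every preperiodic point is rational over some finite extension.
\item Theorem~\ref{tm:B} extends to bases of any dimension; see Corollary~\ref{cor:base}.
\item Our constants are not effective, and characteristic zero is essential to the proof. We do not address the geometric dynamical Bogomolov conjecture of \cite{GV}.
\end{enumerate}
\end{remark}

\subsection{Strategy of the proof}

Weil restriction reduces the problem to the field $\C(t)$. A sequence of counterexamples then defines a single polarized endomorphism over an ultraproduct, with a dense set of small points. The main step, Theorem~\ref{tm:descent}, shows that such a system has small height in suitable coordinates.

A rational point is a rational curve in the total space, so its derivative pairs integrally with every differential form. Hence the part of the cotangent bundle of positive slope vanishes on the small points, and this part defines an invariant foliation transverse to the fibers. Using Green currents, we show that the conormal bundle of such a foliation cannot have positive degree. It follows that the relative canonical bundle has non-positive degree on small points. On the other hand, the direct images of its adjoint bundles are semipositive. These two facts together force the small points to have small coordinates.

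Several ideas are borrowed. Heights on ultraproducts belong to the theory of globally valued fields of Ben Yaacov and Hrushovski \cite{BH}, and they are applied to uniformity questions in \cite{LLY}. The reduction by Weil restriction is used in \cite{LY}. The tension between equidistribution and the discreteness of valuations, which appears here in Lemma~\ref{lm:log}, drives \cite{HS,LY}. Section~\ref{sec:small} adapts the method of Yuan \cite{Yuan}. Differentiating sections is classical for the Mordell conjecture over function fields \cite{Vo}, and the slope arguments follow Miyaoka \cite{Mi} and Campana--P\u aun \cite{CP}. The curvature computation of Section~\ref{sec:foliation} is Demailly's \cite{De}. Theorem~\ref{tm:GV} is used as an input in Section~\ref{sec:proofs}.

\subsection{Notations and conventions}

In Sections~\ref{sec:foliation} to~\ref{sec:proofs}, $K$ denotes $\C(t)$, and $N\geq1$ denotes the dimension of $X$. Line bundles are often written additively, and we omit obvious pull-backs. A \emph{model} of a $K$-variety is an integral projective variety over $\p^1$ whose generic fiber is birationally identified with it. Projective bundles parametrize quotient lines.

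\section{Invariant foliations in a family of endomorphisms}\label{sec:foliation}

\subsection{The degree of the conormal bundle}

In this section, $(X,f,L)$ is a single polarized endomorphism over $K$. Let $\cX\subset\p^1\times\p^r$ be the closure of $X$. We write $\pi$ for the projection of any model to $\p^1$.

On a high enough model, $L_n:=d^{-n}(f^n)^*\cO(1)$ is a semiample $\Q$-line bundle. Fix an isomorphism $f^*L\simeq L^{\otimes d}$. It identifies $L_{n+1}-L_n$ with a vertical $\Q$-divisor, and the Nullstellensatz gives an effective divisor $V$ on $\p^1$ such that
\begin{equation}\label{eq:tate}
-d^{-n}\pi^*V\leq L_{n+1}-L_n\leq d^{-n}\pi^*V\qquad(n\geq0).
\end{equation}
Intersection numbers involving $L_n$ therefore converge, and we denote their limits with the symbol $\bar L$. Since $(L_n^{N+1})=d^{-n}(L_0^{N+1})$, we have $(\bar L^{N+1})=0$.

\begin{proposition}\label{prop:foliation}
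Let $U\subset\Omega_{K(X)/\C}$ be a $K(X)$-subspace of dimension $q\geq1$ with
\[dt\notin U,\qquad f^*U\subset U,\qquad dU\subset U\wedge\Omega_{K(X)/\C}.\]
Let $\cZ$ be a smooth model of $X$, $\cN$ a line bundle on $\cZ$, and $\nu:\cN\to\Omega^q_\cZ$ a non-zero morphism with values in $\bigwedge^qU$. Then $(\cN\cdot\bar L^N)\leq0$.
\end{proposition}

Let $\theta$ be the Fubini--Study form of $\p^r$. On a dense Zariski open set $O$ of the smooth locus of $\cX\cap\{t\neq\infty\}$, the kernel $\cG$ of $U$ is a subbundle of rank $N-q+1$ of the tangent bundle, and $dt$ does not vanish on it. For $y\in O$, set
\[\lambda(y):=\min\{\|\xi\|_\theta^2\,:\ \xi\in\cG_y,\ dt(\xi)=1\}.\]

\begin{lemma}\label{lm:bounded}
There is a cofinite set $\Lambda\subset\C$ such that $\lambda$ is bounded above each compact subset of $\Lambda$.
\end{lemma}

We prove the lemma in the next subsection.

\begin{proof}[Proof of Proposition~\ref{prop:foliation}]
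We may assume that $\cZ$ dominates $\cX$. Shrink $\Lambda$ so that, above $\Lambda$, the map $f$ and the isomorphism $f^*L\simeq L^{\otimes d}$ are regular on $\cX$, and $\cZ$ has smooth connected fibers $Z_t$, birational to those of $\cX$, with $\nu|_{Z_t}\neq0$. Let $S=\p^1\setminus\Lambda$, and let $\rho(t)$ be the spherical distance from $t$ to $S$. Suppose that $(\cN\cdot\bar L^N)>0$.

\medskip\noindent\textbf{Step 1. A function vanishing at the punctures.}
Choose a rational $\epsilon>0$ with $((\cN-\epsilon\pi^*S)\cdot\bar L^N)>0$. Write $\cN-\epsilon\pi^*S=A-A'$ with $A,A'$ ample. The polynomial
\[((A+m\bar L)^{N+1})-(N+1)((A+m\bar L)^N\cdot A')\]
has leading term $(N+1)m^N((A-A')\cdot\bar L^N)$. Fix an integer $m\geq1$ for which it is positive.

By Siu's inequality \cite[Theorem~2.2.15]{Laz}, the class $\cN+mL_n-\epsilon\pi^*S$ is big for every large $n$. Let $s$ be a non-zero section of its $\ell$-th multiple, on a model isomorphic to $\cZ$ above $\Lambda$.

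Above $\Lambda$, let $\|\cdot\|_j$ be the metric on $\cO(1)$ obtained by pulling back the Fubini--Study metric by $f^j$ and taking the $d^j$-th root. Its curvature is $T_j=d^{-j}(f^j)^*\theta$. The Nullstellensatz gives (see \cite[Lemma~3.4]{GV})
\[\bigl|\log(\|\cdot\|_{j+1}/\|\cdot\|_j)\bigr|\leq C_0d^{-j}(1+|\log\rho|).\]
Using $\|\cdot\|_j$ on the factor $\cO(m\ell)$ of $s$, we obtain a continuous positive $(q,q)$-form and a function on $\Lambda$:
\[\Psi_j:=\|s\|_j^{2/\ell}\,\mathrm i^{q^2}\nu\wedge\bar\nu,\qquad I_j(t):=\int_{Z_t}\Psi_j\wedge T_j^{N-q}.\]

Fix $n$ so large that $\kappa:=2\epsilon-4mC_0d^{-n}$ is positive, and let $\theta_\cZ$ be a K\"ahler form on $\cZ$. For $j\geq n$ we have $\Psi_j\leq C\rho^\kappa\theta_\cZ^q$, with $C$ independent of $j$. The integral of $\theta_\cZ^q\wedge T_j^{N-q}$ over $Z_t$ depends neither on $j$ nor on $t$, so $I_j\leq C'\rho^\kappa$.

The metrics converge uniformly on each fiber. By the continuity theorem of Bedford and Taylor \cite{BT}, $I_j$ converges pointwise to
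\[I(t)=\int_{Z_t}\Psi_\infty\wedge T_t^{N-q}\leq C'\rho(t)^\kappa,\]
where $T_t$ is the pull-back to $Z_t$ of the Green current of $f_t$.

\medskip\noindent\textbf{Step 2. Subharmonicity.}
For a holomorphic $q$-form $\nu$ and a smooth real function $\chi$, put $\nu'=\partial\nu+\partial\chi\wedge\nu$. Then
\[\ddb\bigl(e^\chi\,\mathrm i^{q^2}\nu\wedge\bar\nu\bigr)=e^\chi\bigl(\ddb\chi\wedge\mathrm i^{q^2}\nu\wedge\bar\nu+\mathrm i^{(q+1)^2}\nu'\wedge\bar\nu'\bigr).\]
Locally, $\Psi_j$ has this form with $\chi$ the difference of a psh function and $m$ times a potential of $T_j$. Regularizing the psh function gives
\[\ddb\Psi_j\wedge T_j^{N-q}\geq-m\,\Psi_j\wedge T_j^{N-q+1}.\]

On $\cG_y$, linear algebra gives
\[\theta^{N-q+1}=(N-q+1)\,\lambda(y)\,\theta^{N-q}\wedge\mathrm i\,dt\wedge d\bar t.\]
The differential of $f$ preserves $\cG$ and $dt$, and the product of a form with $\Psi_j$ depends only on its restriction to $\cG$. Hence, on a dense open set,
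\[\Psi_j\wedge T_j^{N-q+1}=(N-q+1)\,d^{-j}(\lambda\circ f^j)\,\Psi_j\wedge T_j^{N-q}\wedge\mathrm i\,dt\wedge d\bar t.\]
By Lemma~\ref{lm:bounded}, $\ddb I_j\geq-C''d^{-j}I_j\,\mathrm i\,dt\wedge d\bar t$ on each compact subset of $\Lambda$. So $I$ agrees almost everywhere with a subharmonic function, which tends to $0$ at $S$. By the maximum principle, $I=0$ almost everywhere.

\medskip\noindent\textbf{Step 3. Positivity.}
Take $t$ with $s|_{Z_t}\neq0$ and $I(t)=0$. If $q=N$, this is already absurd. Assume $q<N$.

Since $U$ is integrable, a dense Zariski open subset of $Z_t$ is covered by charts $(z,w)\in\C^q\times\C^{N-q}$ in which $s$ does not vanish and $\nu$ is a unit times $dz_1\wedge\dots\wedge dz_q$. Let $u$ be a continuous potential of $T_t$ in such a chart. By slicing, $I(t)=0$ implies $(\ddb_wu(z,\cdot))^{N-q}=0$ for almost every $z$, hence for every $z$ by continuity.

Thus $u$ is a maximal psh function on each slice. Comparing slice by slice, we see that $u$ is maximal, so $T_t^N=0$ in the chart \cite{BT}. But $T_t^N$ has positive total mass, and it gives no mass to proper analytic subsets because its potentials are continuous. This is a contradiction.
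\end{proof}

\subsection{Invariant foliations have bounded slope}

\begin{proof}[Proof of Lemma~\ref{lm:bounded}]
Take a smooth model $\cX'\to\cX$ on which, above $\C$, the bundle $\cG$ extends to a subbundle $\cG'$ of the pull-back of $T_\C\oplus T_{\p^r}$, and the image of $dt:\cG'\to\cO$ is an invertible ideal $\cO(-E)$. The norm of $dt$ on $\cG'$ is $(1+\lambda)^{-1/2}$. It therefore suffices to show that $E$ does not meet the generic fiber.

Choose a hypersurface section $P$ of $X$ whose complement lies in $O$ and is not modified by $\cX'\to\cX$, and whose pull-back is at least $E$ on the generic fiber. Let $\phi$ be a map from a smooth projective curve over $\bar K$ to $X_{\bar K}$, with image not contained in $P$. Denote by $\tau(\phi)$ the degree of the pull-back of $E$ by the lift of $\phi$. Then $\tau(\phi)\leq C\deg\phi^*L$.

If the image of $f\circ\phi$ is not contained in $P$ either, then
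\[\tau(f\circ\phi)\leq\tau(\phi).\]
Indeed, $f$ extends locally to the ambient space, so its differential induces a regular map from the pull-back of $\cG'$ by $\phi$ to its pull-back by $f\circ\phi$. This map preserves $dt$.

Suppose that $E$ meets the generic fiber. A very general complete intersection curve of that fiber gives a map $\phi_0$ with $\tau(\phi_0)>0$, whose image lies in none of the sets $f^n(P)$. For each $n$, choose $\phi_n$ and a finite cover $g_n$, of some degree $e_n$, with $f^n\circ\phi_n=\phi_0\circ g_n$. Then
\[e_n\tau(\phi_0)\leq\tau(\phi_n)\leq C\deg\phi_n^*L=Cd^{-n}e_n\deg\phi_0^*L,\]
which is impossible for large $n$.
\end{proof}

\section{Heights over an ultraproduct}\label{sec:ultra}

\subsection{The setting}

Fix a non-principal ultrafilter on $\mathbb N$. Limits in $i$, the symbols $O$ and $o$, and assertions about the index $i$ are all understood along this ultrafilter. Let $\sC\subset\sK$ be the ultrapowers of $\C\subset K$.

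A finite collection of varieties, morphisms and coherent sheaves over $\sK$ is represented by a sequence of such objects over $K$, which we mark with the index $i$. Conversely, subvarieties of $\p^r$ of bounded degree define a subvariety over $\sK$. By spreading out and \L o\'s's theorem, geometric integrality, normality, dimensions, degrees and spaces of sections are preserved in both directions.

Fix positive integers $H_i\to\infty$. For $a=(a_i)\in\sK$, set $h(a)=\lim_i\deg(a_i)/H_i$, and use the same rescaled height on projective spaces. Define
\[\KK:=\{a\in\sK\,:\ h(a)<\infty\},\qquad\KK_0:=\{a\in\sK\,:\ h(a)=0\}.\]
These fields contain $\sC(t)$, are algebraically closed in $\sK$, and are stable under $\partial=d/dt$.

Let $W$ be an integral projective $\KK$-variety of dimension $n$. A morphism $\Phi:W\to\p^a$ over $\KK$ gives a base point free line bundle $\Phi_i^*\cO(1)$ on a high enough model of $W_i$. A \emph{model bundle} is a $\Q$-linear combination of such sequences, up to isomorphism. It is \emph{free} if the coefficients can be taken non-negative. Model bundles have heights and intersection numbers
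\[h_D(w)=\lim_i\frac{\deg w_i^*D_i}{H_i},\qquad(D^{(0)}\cdots D^{(n)})=\lim_i\frac{(D_i^{(0)}\cdots D_i^{(n)})}{H_i},\]
where $w_i$ is viewed as a section over $\p^1$. These limits are finite.

The constant map to the point $(t^{H_i})$ defines a free bundle $F$ with $h_F=1$. If $W$ maps to a complex projective variety, any line bundle on the latter defines a model bundle, being a difference of very ample ones.

\begin{lemma}\label{lm:siu}
Let $A,A'$ be free model bundles on $W$, with $n\geq1$ and $(A^{n+1})>(n+1)(A^n\cdot A')$. Then $h_{A-A'}\geq0$ on $W(\KK)$ outside a proper closed subset.
\end{lemma}

\begin{proof}
Add to $A$ and $A'$ the same small multiple of $A+A'+E$, where $E$ comes from a closed embedding of $W$, and clear denominators. We may then assume that there are models $\cW_i$ which each of $A$ and $A'$ embeds in some $\p^1\times\p^b$.

Let $Y\subset W$ be a closed $\KK$-subscheme of dimension $e$, with closures $\cY_i\subset\cW_i$. These are flat over $\p^1$, with a Hilbert polynomial $P$ independent of $i$. By Gotzmann's regularity theorem, there is $j_0$, independent of $i$, such that for $j\geq j_0$ the bundle $jA$ on $\cY_i$ has no higher direct images, and its direct image is a quotient bundle of $\Sym^j\cO_{\p^1}^{b+1}$.

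The degree $u_i(j)$ of this quotient is the height of the $j$-th Hilbert point of $Y_i$. So $u_i(j)=O(H_i)$ for each fixed $j$. Moreover, $h^0(\cY_i,jA)=u_i(j)+P(j)$ is the Euler characteristic, a polynomial in $j$ of degree at most $e+1$. By interpolation, its coefficients are $O(H_i)$. Therefore
\begin{equation}\label{eq:HS}
\lim_i\frac{h^0(\cY_i,jA)}{H_i}=\frac{(A^{e+1}\cdot Y)}{(e+1)!}\,j^{e+1}+O(j^e).
\end{equation}

Now let $\cY_i$ be the pull-back of a general hyperplane by the map to $\p^b$ that defines $A'$. It is reduced and contains no component of a fiber, so it is flat. It defines a divisor $Y$ over $\sC\subset\KK$ in the ambient space, hence a $\KK$-subscheme of $W$. Restricting $j$ times to $\cY_i$ gives
\[h^0(\cW_i,j(A-A'))\geq h^0(\cW_i,jA)-j\,h^0(\cY_i,jA).\]
By \eqref{eq:HS} for $W$ and for $Y$, the right-hand side is positive for some $j$ independent of $i$. Non-zero sections $s_i$ define a non-zero section $s$ on $W_{\sK}$, and $h_{A-A'}(w)\geq0$ whenever $s(w)\neq0$.
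\end{proof}

\subsection{Small points}\label{sec:small}

Let $(X,f,L)$ be a polarized endomorphism over $\KK$. The $L_n$ are free model bundles. Since the Nullstellensatz identities have coefficients in $\KK$, the inequalities \eqref{eq:tate} hold with $\deg V_i=O(H_i)$. The limits in $n$ and in $i$ therefore commute, and
\[\hh(x):=\lim_nh_{L_n}(x)=\lim_i\frac{\hh_{f_i}(x_i)}{H_i}\]
satisfies $|\hh-h_{L_n}|\leq Cd^{-n}$. For a model bundle $D$ on a birational modification $X'$ of $X$, set
\[\deg D:=(D\cdot\bar L^N)/\deg_L(X),\]
so that $\deg F=1$.

\emph{Until the end of Section~\ref{sec:descent}, we assume that}
\[\Sigma:=\{x\in X(\KK)\,:\ \hh(x)=0\}\]
\emph{is Zariski dense.} Note that $f(\Sigma)\subset\Sigma$. A property holds for \emph{general} (resp.\ \emph{very general}) points if it holds outside a proper closed subset (resp.\ a countable union of such subsets).

The very general points of $\Sigma$ are still dense. Indeed, given proper closed sets $Z_1,Z_2,\dots$, choose $x^{(n)}\in\Sigma$ outside $Z_1\cup\dots\cup Z_n$. Put $x_i=x_i^{(n)}$, where $n\leq i$ is the largest integer such that $\hh_{f_i}(x_i^{(n)})\leq H_i/n$ and $x_i^{(n)}\notin Z_{1,i}\cup\dots\cup Z_{n,i}$. Then $x\in\Sigma$, and $x$ avoids every $Z_n$.

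\begin{proposition}\label{prop:fund}
Let $p:W\to X'$ be a surjective morphism of integral projective $\KK$-varieties, with $\dim W=N+e$. Let $\xi$ be a model bundle on $W$ such that $\xi+p^*A$ is free for some free bundle $A$ on $X'$. If the points $w\in W(\KK)$ with $\hh(p(w))=0$ and $h_\xi(w)\leq0$ are dense, then $(\xi^{e+1}\cdot\bar L^N)\leq0$.
\end{proposition}

\begin{proof}
Suppose not. Replace $\xi$ by $\xi-\epsilon F$ and $A$ by $A+\epsilon F$, with $\epsilon>0$ small. The intersection number stays positive, and $h_\xi\leq-\epsilon$ on the given points.

Put $P=\xi+A+m\bar L$. Products containing $\bar L^{N+1}$ or $A^2\cdot\bar L^N$ vanish, since these classes come from $X'$. Hence
\[(P^{N+e+1})-(N+e+1)(P^{N+e}\cdot A)=\binom{N+e+1}{N}m^N(\xi^{e+1}\cdot\bar L^N)+O(m^{N-1}).\]
Fix $m$ for which this is positive. It remains positive when $\bar L$ is replaced by $L_n$ with $n$ large. Lemma~\ref{lm:siu} then gives $h_\xi+mh_{L_n}\geq0$ at general points. At the given points, this sum is at most $-\epsilon+mCd^{-n}$, which is negative for large $n$.
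\end{proof}

Applying this with $e=0$ and $\xi=\pm(D-cF)$, $c\in\Q$, gives equidistribution.

\begin{corollary}\label{cor:equi}
For every model bundle $D$ on $X'$, we have $h_D(x)=\deg D$ for very general $x\in\Sigma$.
\end{corollary}

\subsection{Lattices and slopes}

Let $\FF=\KK(X)$. A \emph{carrier} is a smooth complex projective variety $\cY$ together with a $\C$-embedding of $\C(\cY)$ in $\FF$. Any two carriers are dominated by a third. Some birational modification of $X$ maps to $\cY$, so line bundles on $\cY$ have a degree.

A general point $x\in X(\KK)$ gives curves $\sigma_i:\p^1\to\cY$, and $h_D(x)=\lim_i\deg(\sigma_i^*D)/H_i$. By Corollary~\ref{cor:equi}, the degree depends only on the numerical class and is non-negative on effective divisors. It is thus a movable curve class on $\cY$.

A \emph{lattice} in a finite-dimensional $\FF$-vector space $E$ is a vector bundle $\cE$ on a carrier with an isomorphism $\cE\otimes\FF\simeq E$, up to pull-back to a higher carrier. We set $\deg E=\deg\det\cE$. Resolving maps to Grassmannians, we see that subspaces and quotients of $E$ inherit lattices, and the degree is additive in exact sequences.

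We call $E$ \emph{non-positive} if all its subspaces have degree $\leq0$. We call it \emph{positive} if $E\neq0$ and all its non-zero quotients have degree $>0$. The following facts are immediate.
\begin{itemize}
\item An extension of non-positive lattices is non-positive.
\item A lattice with a generically injective morphism to a non-positive lattice is non-positive.
\item If $E$ fails to be non-positive, then a subspace of positive degree and minimal dimension is positive.
\end{itemize}

\begin{lemma}\label{lm:tensor}
If $E$ is non-positive, so is $\bigwedge^2E$. If $E$ is positive and $\cE$ is defined on $\cY$, there is $\mu>0$ such that, for all $j$, every quotient bundle of $\Sym^j\cE$ on $\cY$ has degree at least $j\mu$ times its rank.
\end{lemma}

\begin{proof}
For a movable class on a complex projective manifold, the maximal slope $\mu_{\max}$ of subsheaves of a vector bundle is attained, and it is additive under tensor products \cite[\S2 and Theorem~4.2]{GKP}. A saturated subsheaf gives a subbundle on a blow-up, whose degree is at least as large. So, on every carrier on which $\cE$ is defined, $\mu_{\max}(\cE)\leq0$ in the first case and $\mu_{\max}(\cE^\vee)<0$ in the second. Exterior and symmetric powers are direct summands of tensor powers, and the lemma follows.
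\end{proof}

\section{Descent of systems with many small points}\label{sec:descent}

We keep the notations of Section~\ref{sec:ultra}. This section proves the following result.

\begin{theorem}\label{tm:descent}
Let $(X,f,L)$ be a polarized endomorphism over $\KK$ with $X$ normal. If $\Sigma$ is Zariski dense, there is a $\KK$-basis of $H^0(X,L)$ in which the graph of $f$ is defined over $\KK_0$.
\end{theorem}

\subsection{The derivatives of small points}

Let $\Omega$ be the quotient of $\Omega_{\FF/\C}$ by the span of the forms $da-(\partial a)dt$, $a\in\KK$. It is an extension of $\Omega_{\FF/\KK}$ by $\FF\,dt$. Its elements are represented by rational $1$-forms on models of the $X_i$, compatibly with $d$ and $f^*$. Pulling these forms back by the sections $x_i$ defines $x^*\zeta\in\KK\,dt$, for $\zeta\in\Omega$ and general $x\in X(\KK)$.

Call a carrier $\cY$ \emph{large} if $t$ defines a morphism $\cY\to\p^1$ and $\C(\cY)$ generates $\FF$ over $\KK$. Then $\Omega^1_\cY\otimes\FF\to\Omega$ is onto, and we denote by $\Omega(\cY)$ the quotient lattice. The pull-back of a regular form is regular, so:
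\begin{enumerate}
\item[(i)] for general $x\in X(\KK)$, the map $x^*$ extends to morphisms $\sigma_i^*\Omega(\cY)\to\Omega^1_{\p^1}$;
\item[(ii)] on a high enough smooth model $\cZ_i$ of $X_i$, the bundle $\Omega(\cY)$ maps regularly to $\Omega^1_{\cZ_i}$.
\end{enumerate}

Consider the $\FF$-subspace
\[\cA:=\{\zeta\in\Omega\,:\ x^*\zeta=0\ \text{for general }x\in\Sigma\}.\]
We have $dt\notin\cA$. We also have $f^*\cA\subset\cA$, because $x^*f^*\zeta=f(x)^*\zeta$. A subspace $U\subset\cA$ is \emph{admissible} if $f^*U\subset U$ and $\Omega/U$ is non-positive for the lattice induced by every $\Omega(\cY)$.

\begin{lemma}\label{lm:admissible}
The subspace $\cA$ is admissible.
\end{lemma}

\begin{proof}
Otherwise, for some lattice $\Omega(\cY)$, the space $\Omega/\cA$ contains a positive subspace. Represent it by a vector bundle $\cS$ on a carrier $\cY'$, and let $X'$ be a modification of $X$ which maps to $\cY'$. Let $\xi=\cO(1)$ on $\p(\cS)$.

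For general $x\in\Sigma$, the map $x^*$ factors through $\Omega/\cA$. By the definition of $\cA$, it is non-zero on $\cS$ for a dense set of $x\in\Sigma$. Each such $x$ defines a $\KK$-point $w_x$ of $\p(\cS)\times_{\cY'}X'$. By (i), the corresponding quotient line of $\sigma_i^*\cS$ is a subsheaf of $\Omega^1_{\p^1}$. Hence $h_\xi(w_x)\leq0$.

Let $W$ be a component of the closure of the points $w_x$ which dominates $X'$, and let $e$ be its relative dimension. After enlarging $\cY'$, modifying $X'$ and flattening, we may assume that $W=\cW\times_{\cY'}X'$, where $\cW\subset\p(\cS)$ is flat over $\cY'$ with projection $p$. The sum of $\xi$ and a suitable ample bundle of $\cY'$ is very ample. Proposition~\ref{prop:fund} thus gives $(\xi^{e+1}\cdot\bar L^N)\leq0$ on $W$. By the projection formula,
\[\deg p_*(\xi^{e+1})\leq0.\]

For large $j$, the sheaf $p_*\cO_\cW(j)$ is a quotient bundle of $\Sym^j\cS$, of rank at least $cj^e$ with $c>0$. By Lemma~\ref{lm:tensor}, its degree is at least $c\mu j^{e+1}$. By Riemann--Roch, this degree equals $\frac{j^{e+1}}{(e+1)!}\deg p_*(\xi^{e+1})+O(j^e)$. This is a contradiction.
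\end{proof}

\begin{proposition}\label{prop:cotangent}
For every large carrier $\cY$, we have $\deg\Omega(\cY)\leq0$.
\end{proposition}

\begin{proof}
Let $U$ be an admissible subspace of minimal dimension. We first show that $U$ is integrable. The exterior derivative induces an $\FF$-linear map $\beta:U\to\bigwedge^2(\Omega/U)$. Its kernel $U_1$ satisfies $f^*U_1\subset U_1$.

Fix a large carrier $\cY$, and a carrier $\cY'\to\cY$ on which $\Omega(\cY)$ is defined and $U$, $U_1$ are subbundles. A local section of $U$ has the form $\sum a_j\,d\varphi_j$, with $a_j$ regular on $\cY'$ and $\varphi_j$ regular on $\cY$. Its derivative $\sum da_j\wedge d\varphi_j$ is a section of $\bigwedge^2\Omega(\cY')$. So $\beta$ is a generically injective morphism from the lattice on $U/U_1$ given by $\cY$ to the lattice on $\bigwedge^2(\Omega/U)$ given by $\cY'$.

By Lemma~\ref{lm:tensor}, $U/U_1$ is non-positive, and hence so is $\Omega/U_1$. Thus $U_1$ is admissible, and $U_1=U$ by minimality.

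Suppose $U\neq0$. The spaces $U_i$ satisfy the assumptions of Proposition~\ref{prop:foliation}. By (ii), the determinant $\cN$ of the lattice on $U$ maps regularly to $\Omega^q_{\cZ_i}$, where $q=\dim U$. That proposition gives $(\cN_i\cdot\bar L_i^N)\leq0$, whence $\deg U\leq0$. In all cases, $\deg\Omega(\cY)=\deg U+\deg(\Omega/U)\leq0$.
\end{proof}

\subsection{The logarithmic canonical bundle}

A \emph{toroidal carrier} is a large carrier $\cY$ with a morphism $\pi:\cY\to M$ onto a smooth complex projective variety, such that:
\begin{itemize}
\item $\C(M)\subset\KK$, and the generic fiber of $\pi$ becomes a resolution of $X$ over $\KK$;
\item there are simple normal crossing divisors $\Delta_M$ and $\Delta_\cY=(\pi^*\Delta_M)_{\rm red}$ for which $\pi$ is log smooth, that is, $\pi^*\Omega^1_M(\log\Delta_M)$ is a subbundle of $\Omega^1_\cY(\log\Delta_\cY)$.
\end{itemize}
We write $\Omega_\pi$ for the quotient bundle and $\omega_\pi$ for its determinant.

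Every carrier is dominated by a toroidal one. To see this, descend $X$ and the function field of the carrier to a finitely generated subfield of $\KK$. By \cite[Theorem~2.1]{AK}, a projective morphism with geometrically integral generic fiber becomes toroidal, with smooth source and target, after modifications of both. Discarding the boundary components which do not lie above $\Delta_M$ preserves the subbundle condition.

The inclusion $\C(M)\subset\KK$ gives curves $b_i:\p^1\to M$. For every general $x$, we have $\pi\circ\sigma_i=b_i$.

\begin{lemma}\label{lm:log}
For every toroidal carrier, $\deg\omega_\pi\leq0$.
\end{lemma}

\begin{proof}
Write $b_i^*\Delta_M=\sum_vn_v[v]$. Its degree is at most $CH_i$. Fix an integer $R\geq1$. For $0\leq a\leq R$, choose $c_{a,i}\in K^*$ of degree at most $CH_i$, with order $\lfloor an_v/R\rfloor$ at every $v$ such that $n_v>0$. These define elements $c_a\in\KK$.

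Cover $\cY$ by finitely many Zariski charts with \'etale coordinates, in each of which $\Delta_\cY$ is defined by a product of coordinates. Let $\cY'\to\cY$ be a large carrier on which $z/c_a$ is a morphism to $\p^1$, for each of these boundary coordinates $z$ and each $a$.

Let $x\in X(\KK)$ be general, let $v\in\p^1$, and take a chart containing $\sigma_i(v)$. If $n_v=0$, the lattice $\Omega_\pi$ is generated at $\sigma_i(v)$ by regular forms. Suppose $n_v>0$, and let $z$ be a boundary coordinate. Then $o:=\ord_vz(\sigma_i)$ is an \emph{integer} between $0$ and $n_v$. Let $a$ be the largest index with $\lfloor an_v/R\rfloor\leq o$. Either $a=R$ and $o=n_v$, or $o\leq(a+1)n_v/R-1$. In both cases, $\varphi=z/c_a$ satisfies
\[0\leq\ord_v\varphi(\sigma_i)\leq n_v/R.\]
So $d\varphi$ is a section of $\sigma_i^*\Omega(\cY')$ near $v$, and its image among the relative differentials is $\varphi\,dz/z$.

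Consequently, the image of $\sigma_i^*\Omega(\cY')$ in the relative differentials contains the twist of $\sigma_i^*\Omega_\pi$ by $-\sum_v\lfloor n_v/R\rfloor[v]$. The kernel is a line bundle containing $\Omega^1_{\p^1}$. Therefore
\[\deg\sigma_i^*\Omega(\cY')\geq\deg\sigma_i^*\omega_\pi-NCH_i/R-2.\]
Divide by $H_i$ and take $x$ very general in $\Sigma$. Corollary~\ref{cor:equi} and Proposition~\ref{prop:cotangent} give $\deg\omega_\pi\leq NC/R$. Since $R$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Coordinates of small height}

Let $\FF_0\subset\FF$ be the subfield of functions $\varphi$ such that $\varphi(x)\in\KK_0$ for very general $x\in\Sigma$. Evaluating a linear relation at such points shows that $\FF_0$ and $\KK$ are linearly disjoint over $\KK_0$.

Let $\mu:X'\to X$ be a resolution, and set $V_m:=H^0(X',\omega_{X'}\otimes\mu^*L^{\otimes m})$. This space does not depend on the resolution.

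\begin{lemma}\label{lm:frame}
If $m\geq1$ and $V_m\neq0$, then $V_m$ has a basis whose ratios lie in $\FF_0$.
\end{lemma}

\begin{proof}
We use the following form of the semipositivity theorem; see \cite{PT} and \cite[Theorem~21.1]{HPS}. Let $g:\cZ\to B$ be a fibration of a complex projective manifold over a curve. Let $\mathcal M$ be a line bundle which is $\Q$-linearly equivalent to the sum of a semiample $\Q$-bundle and an effective vertical $\Q$-divisor. Then $\deg g_*(\omega_{\cZ/B}\otimes\mathcal M)\geq0$.

For each $n$, choose a toroidal carrier $\pi_n:\cY_n\to M_n$ on which $L_0$ and $L_n$ are defined. By Lemma~\ref{lm:log} and Corollary~\ref{cor:equi}, every very general $x\in\Sigma$ satisfies
\begin{equation}\label{eq:smalladj}
h_{\omega_{\pi_n}+mL_n}(x)\leq mCd^{-n}\qquad\text{for all }n.
\end{equation}

Let $\dim V_m=s+1$; we may assume $s\geq1$. The image of $X'$ in $\p(V_m)$ is irreducible and non-degenerate. So we can choose very general points $x_0,\dots,x_{s+1}\in\Sigma$ whose images form a projective frame. Let $v_0,\dots,v_s$ be a basis of $V_m$ for which this is the standard frame. We show that $(v_a/v_b)(x)\in\KK_0$ for very general $x\in\Sigma$.

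Fix $n$ and $i$. Let $S\subset\p^1$ be a finite set containing $b_i^{-1}(\Delta_{M_n})$ and the support of $V_i$. Let $B\to\p^1$ be a connected cover of degree $e\geq|S|$, totally ramified above $S$, and let $S_B$ be the reduced preimage of $S$. Let $g:Y_B\to B$ be the normalization of the main component of $\cY_n\times_{M_n}B$.

Log smoothness and logarithmic differentials are compatible with saturated base change \cite{Kato}. So the pull-back $\omega$ of $\omega_{\pi_n}$ satisfies
\[K_{Y_B/B}=\omega+g^*S_B-(g^*S_B)_{\rm red}\leq\omega+g^*S_B.\]
Write $mL_n=mL_0+G$, where $G$ is a $\Q$-Cartier divisor supported above $S_B$. On a resolution $\cZ$ of $Y_B$, the semipositivity theorem applies to $\mathcal M=mL_0+\lceil G\rceil$. It gives a vector bundle $\cE$ on $B$, with generic fiber $V_{m,i}\otimes_K\C(B)$ and $\deg\cE\geq0$.

A local section of $\cE$, viewed as a rational section of $\omega+mL_0$ on the normal variety $Y_B$, has poles bounded by $G+2g^*S_B$. Evaluation at $x$ therefore gives a morphism from $\cE$ to a line bundle $\lambda_x$ with
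\[\deg\lambda_x\leq e\deg\sigma_i^*(\omega_{\pi_n}+mL_n)+2|S|\leq eH_i\bigl(mCd^{-n}+o(1)\bigr),\]
by \eqref{eq:smalladj}. The same holds for $x_0,\dots,x_{s+1}$.

Let $[y,a]$ be the determinant of the evaluations at $x_0,\dots,x_s$, with $x_a$ replaced by $y$. It is a regular section of $\det\cE^{-1}\otimes\lambda_y\otimes\bigotimes_{j\leq s,\,j\neq a}\lambda_{x_j}$. In our basis,
\[\frac{v_a}{v_b}(x)=\frac{[x,a]\,[x_{s+1},b]}{[x,b]\,[x_{s+1},a]}.\]
The numerator and the denominator are sections of the same line bundle, of degree at most $2(s+1)eH_i(mCd^{-n}+o(1))$. This bounds the degree of the ratio on $B$, which is $e$ times its degree on $\p^1$. Hence $h((v_a/v_b)(x))\leq2(s+1)mCd^{-n}$. Letting $n\to\infty$ ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:descent}]
Take $m$ so large that $\mu_*\omega_{X'}\otimes L^{\otimes m}$ is globally generated. This sheaf is torsion-free of rank one, and $X$ is normal. So a rational section $\ell$ of $L$ is regular if and only if $\ell V_m\subset V_{m+1}$.

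By Lemma~\ref{lm:frame}, for $j=m,m+1$ we can write $V_j=e_j\cdot\KK U_j$, where $U_j\subset\FF_0$ is a $\KK_0$-vector space containing $1$. Then
\[H^0(X,L)=\frac{e_{m+1}}{e_m}\cdot\{\varphi\in\KK U_{m+1}\,:\ \varphi U_m\subset\KK U_{m+1}\}.\]
By linear disjointness, the space in braces is spanned by elements of $U_{m+1}$. Thus $H^0(X,L)$ has a basis whose ratios lie in $\FF_0$.

In this basis, both $x$ and $f(x)$ are $\KK_0$-points for very general $x\in\Sigma$. The graph of $f$ has a dense set of $\KK_0$-points, so it is defined over $\KK_0$.
\end{proof}

\section{The uniform Northcott property}\label{sec:proofs}

\subsection{Fields of bounded gonality}

Let $\bK_i$ be function fields of complex curves of gonality at most $\gamma$, with ultraproduct ${}^*\bK$. Let $(X_i,f_i,L_i)$ be polarized endomorphisms of a fixed type over $\bK_i$. Their graphs have bounded degree, so they define a polarized endomorphism $(X,f,L)$ over ${}^*\bK$. Given real numbers $\eta_i\geq1$, set
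\[\Sigma_\eta:=\{x\in X({}^*\bK)\,:\ \hh_{f_i}(x_i)=o(\eta_i)\}.\]

\begin{proposition}\label{prop:gonality}
Assume that $X$ is normal and that $\Sigma_\eta$ is Zariski dense.
\begin{enumerate}
\item If $\eta_i$ is bounded, then over a finite extension of ${}^*\bK$, the triple $(X,f,L)$ is isomorphic to a triple defined over $\sC$. In particular, $(X_i,f_i,L_i)$ is isotrivial.
\item If $\eta_i\to\infty$, then $h(f_i)=o(\eta_i)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\bK_i$ as an extension of $K$ of degree at most $\gamma$. Then ${}^*\bK$ is finite over $\sK$. Let $\mathbf L$ be its algebraic closure, and let $\mathbf L_0\subset\mathbf L$ be the algebraic closure of the field $\{a\in\sK:\deg a_i=o(\eta_i)\}$. If $\eta_i$ is bounded, then $\mathbf L_0=\sC$. In any case, the elements of $\mathbf L_0$ are represented by algebraic functions of height $o(\eta_i)$. So it suffices to show that $(X,f,L)_{\mathbf L}$ descends to $\mathbf L_0$.

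\medskip\noindent\textbf{Step 1. Weil restriction.}
Let $R$ be the Weil restriction of $X$ to $\sK$, and let $g$ be the induced endomorphism. Over $\mathbf L$, this is the product of the conjugates of $(X,f)$, polarized by the product of the conjugates of $L$. The bijection $R(\sK)=X({}^*\bK)$ preserves canonical heights.

The closure of $\Sigma_\eta$ in $R$ is mapped into itself by $g$. Its components are geometrically integral, since they have dense sets of rational points. Among the components which dominate $X$, those of maximal dimension are mapped onto one another, because $g$ is finite. One of them is therefore periodic.

Let $Y$ be its normalization, endowed with an iterate $g^p$ and a very ample power of the polarization. It maps equivariantly onto $(X,f^p)$, and it has a dense set of $\sK$-points of canonical height $o(\eta_i)$.

\medskip\noindent\textbf{Step 2. The system $Y$ descends to $\mathbf L_0$.}
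Let $H_i$ be the least height of the Chow point of the graph of $g_i^p$ on $Y_i$, over all $K$-bases of the sections of the polarization. We use bases which attain this minimum. If $H_i=o(\eta_i)$, there is nothing to prove. Otherwise, $\eta_i=O(H_i)$, and there are two cases.

Suppose $H_i\to\infty$. Then $Y$ is defined over the field $\KK$ attached to $(H_i)$, and its points of height $o(\eta_i)$ belong to $\Sigma$. Theorem~\ref{tm:descent} gives $K$-bases in which the Chow point has height $o(H_i)$. This contradicts the minimality of $H_i$.

Suppose $H_i$ is bounded, so that $\eta_i$ is bounded too. The elements of $\sK$ of bounded degree form the function field $\sC(t)$. Thus $Y$ is defined over $\sC(t)$, and it has a dense set of rational points of canonical height zero. By Theorem~\ref{tm:GV}, it descends to $\sC=\mathbf L_0$.

\medskip\noindent\textbf{Step 3. The system $X$ descends to $\mathbf L_0$.}
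Write $Y_{\mathbf L}=Y_0\otimes_{\mathbf L_0}\mathbf L$. The triple $(X,f,L)$ and the surjection from $Y_0$ to $X$ are defined over a finitely generated extension of $\mathbf L_0$, which we may assume is transcendental. We regard it as a function field with constant field $\mathbf L_0$.

The image of $Y_0(\mathbf L_0)$ in $X$ is dense, has bounded height and is stable under $f^p$. It therefore consists of points of canonical height zero. Theorem~\ref{tm:GV} concludes the proof.
\end{proof}

\subsection{Proof of Theorems~\ref{tm:A} and~\ref{tm:B}}

A counterexample to either statement, for given constants, involves only countably many elements of $\bk$. It descends to a countable algebraically closed subfield, which embeds in $\C$. By specialization, an extension of algebraically closed constant fields changes neither gonality, heights and isotriviality, nor the existence of the required closed sets. We may thus assume $\bk=\C$.

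\begin{proof}[Proof of Theorem~\ref{tm:A}]
Suppose that $(X_i,f_i,L_i)$ is a counterexample for $c=1/i$ and $D=i$. Put $\eta_i=\max(1,h(f_i))$. Both conclusions of Proposition~\ref{prop:gonality} are impossible, so the closure $Z$ of $\Sigma_\eta$ is a proper subset of $X$. Moreover $f(Z)\subset Z$.

The sets $Z_i$ are proper, are mapped into themselves by $f_i$, and have bounded degree. By the choice of $f_i$, there is $x_i\in X_i(\bK_i)\setminus Z_i$ with $\hh_{f_i}(x_i)\leq\eta_i/i$. Then $(x_i)\in\Sigma_\eta\setminus Z$, which is absurd.
\end{proof}

For Theorem~\ref{tm:B} we need a finiteness statement.

\begin{lemma}\label{lm:finite}
Let $(X,f,L)$ be of type $(r,\delta,d)$ over an algebraically closed field of characteristic zero. The number of closed sets $Y\subset X$ of degree at most $D$ with $f(Y)=Y$ is bounded in terms of $r,\delta,d,D$.
\end{lemma}

\begin{proof}
The pairs $((X,f),Y)$ form a constructible subset of a product of Chow varieties. It suffices to show that, over $\C$, the fibers of the projection to $(X,f)$ are countable, for they are then finite and of bounded cardinality.

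Each component of $Y$ is periodic, so it has a dense set of periodic points \cite[Theorem~2.4]{GV}. It is thus the intersection of the hypersurfaces of degree $D$ through a suitable finite set of periodic points. Since $f$ has countably many periodic points \cite[Lemma~2.5]{GV}, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:B}]
We first prove the statement for points $x\in X(\bK)$, when $\gon(\bK)\leq\gamma$. Suppose that $(X_i,f_i,L_i)$ is a counterexample for $\varepsilon=1/i$ and $n_0=D=i$. Take $\eta_i=1$, and let $Z$ be the closure of $\Sigma_\eta$.

The decreasing sequence $f^n(Z)$ stabilizes at some $Y=f^{n_1}(Z)$. Then $f$ permutes the components of $Y$, and each of them contains a dense subset of $\Sigma_\eta$. Apply Proposition~\ref{prop:gonality} to the normalizations of the components of positive dimension, with an iterate of $f$ and a power of $L$. We find that all components of $Y_i$ are isotrivial, and that their normalizations become constant over extensions of bounded degree.

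Let $x\in\Sigma_\eta$. The point $f_i^{n_1}(x_i)$ lifts to one of these constant systems over an extension of bounded degree. On a constant system, the canonical height is the Weil height. Hence $\hh_{f_i}(x_i)$ is a rational number with bounded denominator. As it tends to zero, it vanishes.

The sets $Y_i$ satisfy (1) and have bounded degree. By the choice of $f_i$, there are points $x_i$ with $\hh_{f_i}(x_i)\leq1/i$ such that $\hh_{f_i}(x_i)>0$ or $f_i^i(x_i)\notin Y_i$. Since $(x_i)\in\Sigma_\eta$, both alternatives are impossible. This proves the statement for rational points, with some constants $\varepsilon,n_0,D'$.

For the general statement, let $Y$ be the union of all closed subsets of $X_{\bar\bK}$ which have degree at most $D'$ and satisfy (1). By Lemma~\ref{lm:finite}, $Y$ is closed and has bounded degree. It is Galois invariant and satisfies (1). The height of $x$ relative to $\bK(x)$ is $[\bK(x):\bK]\,\hh_f(x)$, so (2) follows from the first part applied over $\bK(x)$.
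\end{proof}

\section{Applications}

\subsection{Preperiodic points and lower bounds for the height}

\begin{proof}[Proof of Corollaries~\ref{cor:UB} and~\ref{cor:Lang}]
Preperiodic points have canonical height zero. Those of gonality at most $\gamma$ therefore lie in $f^{-n_0}(Y)$, with $Y$ as in Theorem~\ref{tm:B}. This set has bounded degree, and it is proper because $f$ is not isotrivial. It is finite if $f$ has no periodic isotrivial subvariety of positive dimension.

For Corollary~\ref{cor:Lang}, a point with dense orbit cannot belong to the set $Z$ of Theorem~\ref{tm:A}, since $f(Z)\subset Z\subsetneq X$.
\end{proof}

\subsection{Bases of arbitrary dimension}

\begin{corollary}\label{cor:base}
Let $B$ be a normal projective $\bk$-variety of degree at most $\gamma$ in some projective space, and define heights on $\bK=\bk(B)$ with respect to $\cO(1)$. There are $\varepsilon>0$ and $n_0,D$, depending only on $r,\delta,d,\gamma$, with the following property. Every $(X,f,L)$ of type $(r,\delta,d)$ over $\bK$ has a closed subset $Y$ of degree at most $D$, satisfying (1) of Theorem~\ref{tm:B}, such that every $x\in X(\bK)$ with $\hh_f(x)\leq\varepsilon$ has $\hh_f(x)=0$ and $f^{n_0}(x)\in Y$.
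\end{corollary}

\begin{proof}
Choose a finite linear projection $B\to\p^b$. Let $\bk'$ be the algebraic closure of the function field of the Grassmannian of lines of $\p^b$, and let $\Gamma$ be the preimage in $B$ of the generic line. This is an integral curve over $\bk'$, of gonality at most $\gamma$, and the inclusion $\bK\subset\bk'(\Gamma)$ preserves heights.

Apply Theorem~\ref{tm:B} over $\bk'(\Gamma)$. By Lemma~\ref{lm:finite}, the resulting set $Y$ is defined over $\bar\bK$, and the union of its Galois conjugates has bounded degree. It remains to check that each component $V$ is isotrivial over $\bk$.

Let $V$ be defined over the function field of a finite cover $B_1\to B$. The preimage in $B_1$ of the generic line is irreducible. Since $V$ is isotrivial along this curve, the normalized fibers of $V$ at two general points of the curve are isomorphic as polarized dynamical systems. Such pairs of points are dense in $B_1\times B_1$. Fixing one of the two points to be a general $\bk$-point shows that $V$ is isotrivial.
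\end{proof}

\end{document}
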